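\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.0in]{geometry}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\NN}{\mathcal N}
\newcommand{\GG}{\mathcal G}
\newcommand{\TT}{\mathcal T}
\newcommand{\WW}{\mathcal W}
\newcommand{\DD}{\mathcal D}
\newcommand{\FF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\tM}{\widetilde M}
\newcommand{\IP}[1]{\left<#1\right>}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\divg}{div}

\begin{document}

\title{Type III decay for Ricci flow on aspherical four-manifolds}
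\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an immortal Ricci flow on a closed aspherical four-manifold with diameter $O(t^{1/2})$ has curvature $O(t^{-1})$. No symmetry or curvature hypothesis is made. The rescaled metrics either subconverge smoothly to Einstein metrics, or collapse with bounded curvature and acquire a nilpotent symmetry. When the Euler characteristic vanishes the estimate holds a priori, with constants depending only on the diameter bound, and it prevents the formation of singularities.
\end{abstract}


\maketitle

\section{Introduction}

A family of metrics $g(t)$ on a closed manifold $M$ solves the \emph{Ricci flow} if
\begin{align*}
\frac{\partial}{\partial t} g = -2 \Rc.
\end{align*}
The long-time behavior of an \emph{immortal} solution, one defined on $[0,\infty)$, is encoded in its blowdowns $s^{-1}g(st)$, $s \to \infty$, which often collapse. Lott \cite{Lott1, Lott2} developed a theory of blowdown limits under the two hypotheses
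\begin{align} \label{hyp}
|\Rm| = O(t^{-1}), \qquad \diam(g(t)) = O(t^{1/2}),
\end{align}
the first of which is called the \emph{type III} condition. Collapsed limits then have a nilpotent symmetry \cite{CFG}. For aspherical four-manifolds Lott described the limits with abelian symmetry (\cite{Lott2} Proposition 4.80). Gindi and Streets \cite{GS} studied four-dimensional flows with a nilpotent symmetry of codimension one, allowing also a three-form. They proved that these flows are immortal and satisfy (\ref{hyp}), and classified their blowdown limits over a circle. Further results on flows with nilpotent symmetry appear in \cite{Gindi, Wood}.

To apply this theory to a flow without symmetry one must know that the flow is type III. In dimension three every immortal flow is, by a theorem of Bamler \cite{Bam0} which depends on Hamilton--Ivey pinching and on canonical neighborhoods. In dimension four these tools are missing and the statement is false. A Ricci-flat K3 surface is a counterexample with constant diameter, and the K\"ahler--Ricci flow gives many other counterexamples \cite{TZ}. To our knowledge the type III bound has been established in this dimension only for special flows, such as symmetric, K\"ahler or perturbative ones. Our first main result is that on aspherical four-manifolds the second hypothesis in (\ref{hyp}) implies the first.

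\begin{thm} \label{t:main1}
Let $M$ be a closed aspherical four-manifold, and let $g(t)$ be an immortal Ricci flow on $M$ with $\diam(g(t)) = O(t^{1/2})$ as $t \to \infty$. Then
\begin{align*}
\sup_{M \times [0,\infty)} t\, |\Rm| < \infty.
\end{align*}
Moreover, every sequence $s_i \to \infty$ has a subsequence for which the following holds.
\begin{enumerate}
\item If $\chi(M) \neq 0$, then $s_i^{-1} g(s_i)$ converges smoothly, modulo diffeomorphisms, to an Einstein metric on $M$ with $\Rc = -\frac12 g$.
\item If $\chi(M) = 0$, then the flows $s_i^{-1} g(s_i t)$ collapse. Their lifts to the universal cover converge in the pointed smooth sense to a Ricci flow defined for $t \in (0,\infty)$, on which a simply connected nilpotent Lie group of dimension $k \geq 1$ acts freely by isometries. If $k = 1$, the limit is the expanding soliton $\mathbb H^3 \times \R$.
\end{enumerate}
\end{thm}

\begin{rmk}
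\begin{enumerate}
\item The theorem removes the curvature hypothesis from Lott's description of blowdown limits on aspherical four-manifolds. It also shows that $M$ either is Einstein, or fibers with infranil fibers over an aspherical orbifold of lower dimension.
\item The closest earlier result without curvature hypotheses is Bamler's thick-thin decomposition \cite{Bam3}. It gives convergence to a possibly singular Einstein space on the thick part, and no curvature bound on the thin part. In case (2) the thin part is all of $M$.
\item We treat only Ricci flow, which is the case $H \equiv 0$ of \cite{GS}. We do not know whether the type III bound survives without the diameter hypothesis.
\end{enumerate}
\end{rmk}

Our second main result is an a priori estimate in the collapsing case. It does not assume immortality, and its constants depend neither on the manifold nor on the initial metric.

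\begin{thm} \label{t:main2}
For every $D$ there are constants $\Lambda, C$ with the following property. Let $M$ be a closed aspherical four-manifold with $\chi(M) = 0$, and let $g(t)$, $t \in [0,T]$, be a Ricci flow on $M$ such that
\begin{align*}
\diam(g(t)) \leq D t^{1/2} \qquad \text{for } t \in [T/\Lambda, T].
\end{align*}
Then the flow extends smoothly to $[0,2T]$, and $t\,|\Rm| \leq C$ on $M \times [T,2T]$.
\end{thm}

The proofs start from Guth's volume estimate \cite{Guth}, which together with Bamler's estimates \cite{Bam1} bounds the entropy of the universal cover. This is a parabolic counterpart of the noncollapsing of universal covers of aspherical manifolds under curvature bounds (cf. \cite{Fuk1, Zamora}). If $M$ collapses, short deck transformations copy any region of large curvature many times, and Bamler's integral curvature bound \cite{Bam3} then forces the curvature to be bounded at almost every time (\S \ref{s:reg}). At these times a nilpotent symmetry appears. If it has dimension at least two, we show that the symmetric flow is immortal (\S \ref{ss:codim2}). For Ricci flow this extends the global existence statement of \cite{GS} to codimension two, and \cite{LS} contains three-dimensional analogues. If the symmetry has dimension one, singularities of the limit cannot be excluded locally. We prove instead that Lott's modification \cite{Lott2} of the expander entropy \cite{FIN} is monotone \emph{across} the singular times. The value of the Yamabe invariant of hyperbolic three-manifolds then shows that it is constant (\S \ref{ss:energy}--\ref{ss:rigid}).

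If $M$ does not collapse, we must exclude orbifold points from the limit (\S \ref{s:noncoll}). A known topological argument \cite{Zhang, CFSZ} excludes Ricci-flat ALE bubbles. Such bubbles are present when the scalar curvature is bounded \cite{BZ}, but we have no such bound. We produce them by means of a Riccati inequality for a localized difference of total scalar curvature and mass, a quantity modeled on the functionals of \cite{Has, DO}.

\section{Setup and Background} \label{s:setup}

\subsection{Heat kernels and entropy}

All flows are four-dimensional and complete, with bounded curvature on compact time intervals. We write $\square = \partial_t - \Delta$. A flow on $[0,T]$ satisfies $R \geq -2/t$, so on a closed manifold
\begin{align} \label{volmon}
\frac{d}{dt} \left( t^{-2} \Vol(g(t)) \right) = - t^{-2} \int_M \left( R + \frac2t \right) dV \leq 0.
\end{align}
Let $\nu_{x,t;s} = (4\pi\tau)^{-2} e^{-f} dV_{g(s)}$, $\tau = t-s$, be the conjugate heat kernel measure based at $(x,t)$, and let $\NN_{x,t}(\tau) = \int f \, d\nu_{x,t;s} - 2$ be the pointed Nash entropy. We use the curvature scale
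\begin{align*}
r(x,t) = \sup \left\{ \rho \leq \sqrt{t/2} \ : \ |\Rm| \leq \rho^{-2} \text{ on } B_t(x,\rho) \times \left([t-\rho^2,t+\rho^2] \cap [0,T]\right) \right\}.
\end{align*}
It follows from the definition that $|\nabla r| \leq 1$ and $|\partial_t r^2| \leq C$ in the Lipschitz sense.

The next two theorems collect results of Bamler. Their validity on noncompact manifolds is explained in \cite{Bam4} Appendix A.

\begin{thm} \label{t:bam1}
For a Ricci flow on $[0,T]$ the following hold.
\begin{enumerate}
\item (\cite{Bam1} \S\S 2, 3, 11, \cite{HN}) The $W_1$-distance between $\nu_{x,t;s}$ and $\nu_{x',t;s}$ is at most $d_t(x,x')$. Each $\nu = \nu_{x,t;t-\tau}$ has a \emph{center} $y$, which satisfies $\int d_{t-\tau}(y,\cdot) \, d\nu \leq 5 \sqrt{\tau}$ and $\nu\{ d_{t-\tau}(y,\cdot) \geq \rho \} \leq C e^{-\rho^2/9\tau}$. If $\int h \, d\nu = 0$ then $\int h^2 d\nu \leq 2\tau \int |\nabla h|^2 d\nu$.
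\item (\cite{Bam1} Proposition 5.2, Theorems 5.9, 8.1) $\NN_{x,t}(\tau)$ is nonpositive and nonincreasing in $\tau$. For $\tau \leq t/2$,
\begin{align*}
|\nabla_x \NN_{x,t}(\tau)| \leq 2 \tau^{-1/2}, \qquad \Vol B_t(x, A \sqrt\tau) \leq C(A) e^{\NN_{x,t}(\tau)} \tau^2.
\end{align*}
\item (\cite{Bam1} Theorems 6.1, 6.2) If $\rho \leq r(x,t)$, $\tau \leq t/2$, and $y$ is a center of $\nu_{x,t;t-\tau}$, then
\begin{align*}
\Vol B_t(x,\rho) \geq c\, e^{\NN_{x,t}(\rho^2)} \rho^4, \qquad \Vol B_{t-\tau}(y, 8\sqrt\tau) \geq c\, e^{\NN_{x,t}(\tau)} \tau^2.
\end{align*}
\item (\cite{Bam1} Theorem 10.2) There is $\eps_0 > 0$ such that $\NN_{x,t}(\tau) \geq -\eps_0$ implies $|\Rm|(x,t) \leq C/\tau$.
\item (\cite{Bam3} Theorem 2.28, with \cite{Bam1} Theorems 9.8, 9.11) Suppose $T = 1$ and $\NN_{x,t}(t/2) \geq -Y$ for all $x$ and all $t \in [a/2,1]$. For a point $p$ set
\begin{align*}
\Omega(p,a,A) = \Big\{ (x,t) \ : \ a \leq t \leq 1, \ \int d_a(p,\cdot)\, d\nu_{x,t;a} \leq A \Big\}.
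\end{align*}
Then $\iint_{\Omega(p,a,A)} r^{-7/2} \, dV dt \leq C(a,A,Y)$.
\end{enumerate}
\end{thm}

If $\gamma$ is an isometry of all the metrics $g(t)$ and $y$ is a center of $\nu_{x,t;s}$, then Part (1) and the triangle inequality give
\begin{align} \label{displ}
d_s(y,\gamma y) \leq d_t(x,\gamma x) + 10 \sqrt{t-s}.
\end{align}

\begin{thm}[\cite{Bam2}, \cite{Bam3} Theorems 2.16, 2.18, 2.46] \label{t:bam2}
Let $(M_i,g_i(t),x_i)$ be pointed flows on $[-T_i,0]$, with $T_i \to \infty$ and $\NN_{x_i,0}(1) \geq -Y$.
\begin{enumerate}
\item If $\NN_{x_i,0}(\tau) \to W$ for every $\tau > 0$, then a subsequence converges to the flow of a complete gradient shrinking soliton with entropy $W$, on an orbifold with isolated singularities. If $W < 0$ the limit is not $\R^4$.
\item If $\int_{-T_i/2}^0 \int |\Rc|^2 d\nu_{x_i,0;t}\, dt \to 0$, then a subsequence converges to the static flow on a complete Ricci-flat orbifold with isolated singularities.
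\end{enumerate}
In both cases the metrics and conjugate heat kernels converge smoothly on compact subsets of the regular part, for $t<0$. Points at a fixed time $t < 0$ with curvature scale at least $c$, whose $c$-balls have $\nu_{x_i,0;t}$-measure at least $c$, subconverge to regular points.
\end{thm}

Since $\square R = 2|\Rc|^2$ and $R \geq -4/T_i$ at time $-T_i/2$, the hypothesis of (2) holds whenever $R(x_i,0) \to 0$. We will arrange the hypothesis of (1) by the pigeonhole principle. Given uniformly bounded monotone functions $F_i$ on intervals $[\tau_i',\tau_i'']$ with $\tau_i''/\tau_i' \to \infty$, there are $\tau_i' \ll \tau_i \ll \tau_i''$ such that a subsequence of $F_i(\tau_i \tau)$ converges to a constant independent of $\tau$.

\subsection{Collapsing of aspherical manifolds}

For a closed aspherical manifold $M_i$ we denote by $\tM_i$ its universal cover, and by $\Gamma_i$ its deck group, which is torsion-free. The next result is due to Fukaya \cite{Fuk1, Fuk2} (see also \cite{CFG, FY}).

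\begin{thm} \label{t:fukaya}
Let $(M_i,g_i)$ be closed aspherical four-manifolds with $\Vol(g_i) \to 0$. Assume uniform bounds on the diameter, on the curvature and each of its derivatives, and from below on the injectivity radius of $\tM_i$. Then a subsequence of $(\tM_i,g_i,\Gamma_i)$ converges in the pointed equivariant smooth topology to a limit $(P,g,\Gamma_\infty)$, and the following hold.
\begin{enumerate}
\item The identity component $\GG$ of $\Gamma_\infty$ is a simply connected nilpotent Lie group of dimension $k \geq 1$, acting freely and properly. The manifold $B = P/\GG$ is contractible, and $M_i$ converges in the Gromov--Hausdorff sense to the compact orbifold $O = P/\Gamma_\infty$.
\item If $k = 1$, then for large $i$ there are Seifert fibrations $M_i \to O$ whose lifts converge in $C^1$ to the projection $P \to B$. The regular fiber represents a generator $z_i$ of an infinite cyclic normal subgroup of $\Gamma_i$, and $\Gamma_i/\IP{z_i} \cong \pi_1^{\mathrm{orb}}(O)$. Elements $\gamma_i \in \Gamma_i$ converging to the identity lie in $\IP{z_i}$ for large $i$.
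\end{enumerate}
\end{thm}

When $k = 1$ we define the \emph{fiber length} $\ell_i(x) = d(x,z_i x)$. It descends to $M_i$, since the conjugates of $z_i$ are $z_i^{\pm1}$. An isometry is controlled in $C^\infty$ by its $C^0$ distance to the identity. Thus, with $\eps_i = \max \ell_i$, we have $z_i = \mathrm{id} + \eps_i (V + o(1))$ smoothly in local coordinates, where the Killing field $V$ generates $\GG$. In particular $\ell_i/\eps_i \to |V|$, the group $\Gamma_\infty$ preserves $\pm V$, and
\begin{align} \label{meas}
\text{the pushforward of } \ell_i^{-1} dV_{g_i} \text{ to } O \text{ converges to } dV_O.
\end{align}
Let $e_\pm$ be the unit vectors at $x$ pointing to $z_i^{\pm1}x$. The nonnegative tensor $\pi_i = \frac12(e_+ \otimes e_+ + e_- \otimes e_-)$ descends to $M_i$, and converges smoothly to $\pi = |V|^{-2} V \otimes V$.

\section{Regularity at almost every time} \label{s:reg}

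\subsection{Entropy of the universal cover}

\begin{prop} \label{p:entropy}
Let $g(t)$, $t \in [0,T]$, be a Ricci flow on a closed aspherical four-manifold $M$. At any time $t>0$ with $\diam(g(t)) \leq D t^{1/2}$, the lifted flow satisfies $\NN_{x,t}(t/2) \geq -Y(D)$ for all $x \in \tM$.
\end{prop}

\begin{proof}
By \cite{Guth} Corollary 3, for every $\rho$ the universal cover of a closed aspherical Riemannian $n$-manifold contains a ball of radius $\rho$ and volume at least $c(n) \rho^n$. Taking $\rho = t^{1/2}$, the volume bound of Theorem \ref{t:bam1}(2) gives a point $x_0$ with $\NN_{x_0,t}(t/2) \geq -C$. The entropy is invariant under deck transformations, and every point lies within distance $Dt^{1/2}$ of the orbit of $x_0$. The gradient bound of Theorem \ref{t:bam1}(2) gives the claim.
\end{proof}

\subsection{Regular times}

\begin{defn}
A \emph{collapsing sequence} is a sequence of Ricci flows $g_i(t)$, $t \in [0,1]$, on closed aspherical four-manifolds $M_i$, such that $\diam(g_i(t)) \leq D t^{1/2}$ on $[\delta_i,1]$ for some $\delta_i \to 0$, and $\Vol(g_i(t)) \to 0$ for every $t \in (0,1]$. We set $m_i(t) = \min_{M_i} r(\cdot,t)$.
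\end{defn}

\begin{prop} \label{p:regtimes}
Given a collapsing sequence and $0 < a < a' < 1$, there are positive constants $\rho_0$ and $C$, depending only on $a,a',D$, such that:
\begin{enumerate}
\item For large $i$ we have $\max_{M_i} r(\cdot,t) \geq \rho_0$ for all $t \in [a,a']$.
\item For $\rho < \rho_0$ and large $i$, the set $\{ t \in [a,a'] : m_i(t) < \rho \}$ has measure at most $C\rho^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
We work on $\tM_i$, where Proposition \ref{p:entropy} applies. Fix a point $p$ and set
\begin{align*}
I_i(t) = \sup_{x \in \tM_i} \int_{B_t(x,D+8)} r^{-7/2} \, dV.
\end{align*}
After moving $x$ by a deck transformation, a center of $\nu_{x,t;a}$ lies within distance $D$ of $p$. Theorem \ref{t:bam1}(1) then gives $B_t(x,D+8) \times \{t\} \subset \Omega(p,a,2D+13)$, so that
\begin{align} \label{Ibound}
\int_a^1 I_i(t)\, dt \leq C
\end{align}
by Theorem \ref{t:bam1}(5). By the second bound in Theorem \ref{t:bam1}(3) and the diameter bound, every ball $B_t(x,D+8)$ with $t \in [a,a']$ has volume at least $c$. If $r < \rho$ everywhere at one such time, then $r \leq C\rho$ everywhere on a time interval of length $\rho^2$. So (\ref{Ibound}) gives $\rho^{2 - 7/2} \leq C$, which proves (1).

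Now suppose $m_i(t) < \rho < \rho_0$. By (1) there is $x$ with $r(x,t) = \rho$. The ball $U = B_t(x,\rho/2)$ has volume at least $c\rho^4$, and $r \leq 2\rho$ on $U$. By (\ref{volmon}), $\Vol(g_i(t)) \to 0$ uniformly on $[a,1]$. So for large $i$ the ball $U$ does not inject into $M_i$, and there is $\gamma \neq 1$ in $\Gamma_i$ with $d_t(x,\gamma x) < \rho$. Since $\gamma$ has infinite order, the points $\gamma^j x$ go to infinity, in steps of length less than $\rho$. Hence $B_t(x,2)$ contains at least $c/\rho$ disjoint translates of $U$, and
\begin{align*}
I_i(t) \geq c\, \rho^{-1} \rho^4 \rho^{-7/2} = c\,\rho^{-1/2}.
\end{align*}
Part (2) now follows from (\ref{Ibound}).
\end{proof}

The functions $m_i^2$ are uniformly Lipschitz, so after passing to a subsequence $m_i$ converges uniformly to a function $m$. By Proposition \ref{p:regtimes} the open set of \emph{regular times}
\begin{align*}
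\TT = \{ t \in (0,1) : m(t) > 0 \}
\end{align*}
has full measure. We can also apply the proposition, with $[a,a'] = [\frac14,\frac12]$, to the collapsing sequences $s^{-1}g_i(st)$, $s \in (0,1]$. This gives $c = c(D) > 0$ and disjoint intervals
\begin{align} \label{Jj}
J_j = [s_j,(1+c)s_j], \qquad s_j \searrow 0, \qquad m \geq c\, s_j^{1/2} \ \text{ on } J_j.
\end{align}

By Shi's estimates and Theorem \ref{t:bam1}(3), Theorem \ref{t:fukaya} applies at each regular time. Passing to a diagonal subsequence, we obtain for each component of $\TT$ a limit flow $(P,g(t))$, groups $\GG \subset \Gamma_\infty$, a number $k = \dim \GG$, and orbifolds $O_t$.

\begin{lemma} \label{l:persist}
Let $t_0 \in \TT$, and suppose that the Ricci flow starting from $(P,g(t_0))$ exists with $|\Rm| \leq K$ on $[t_0,2]$. Then for large $i$ the flow $g_i(t)$ extends to $[0,2]$, with $|\Rm| \leq K+1$ on $[t_0,2]$.
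\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there is a first time $t_i \in (t_0,2]$ at which $\max |\Rm| = K+1$. The flows have uniformly bounded curvature and diameter from $t_0$ until a definite time past $t_i$. Their lifts subconverge to a complete flow of bounded curvature starting from $(P,g(t_0))$, which is the given flow by uniqueness \cite{CZ}. Since the diameters are bounded, $\max|\Rm|$ passes to the limit. This is a contradiction.
\end{proof}

\section{The collapsed case} \label{s:coll}

\subsection{Global existence for symmetry of codimension at most two} \label{ss:codim2}

\begin{prop} \label{p:codim2}
Let $(P,g,\Gamma_\infty)$ be as in Theorem \ref{t:fukaya}, with $k \geq 2$. Then the Ricci flow starting from $g$ exists for all time, with bounded curvature on compact time intervals.
\end{prop}

\begin{proof}
The flow is $\Gamma_\infty$-invariant by uniqueness. Suppose it is maximal on $[0,T)$ with $T < \infty$, and choose $(x_j,t_j)$ with $|\Rm|(x_j,t_j) \to \infty$. Write $\nu^j_t = \nu_{x_j,t_j;t}$. Using $\Gamma_\infty$, we may assume that centers $y_j$ of $\nu^j_0$ lie in a fixed compact set. Since $g$ has bounded geometry, the heat kernels starting at time $0$ are uniformly bounded at a small positive time, and hence at all later times. Thus $\NN_{x_j,t_j}(t_j) \geq -Y$.

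Regard the Lie algebra $\mathfrak g$ of $\GG$ as a space of Killing fields, and fix a norm $\|\cdot\|$ on it. Since $\exp : \mathfrak g \to \GG$ is a diffeomorphism and $\GG$ acts properly, there is $s_0$ with $d_0(y_j,\exp(s_0V)y_j) \geq 1 + 10\sqrt T$ whenever $\|V\| = 1$. By (\ref{displ}),
\begin{align} \label{Vlower}
s_0 |V|(x_j,t_j) \geq d_{t_j}(x_j, \exp(s_0 V) x_j) \geq 1.
\end{align}
A time-independent Killing field satisfies
\begin{align} \label{bochner}
\square |V|^2 = -2 |\nabla V|^2,
\end{align}
and $V$, $\nabla V$ grow at most exponentially in space. So the quadratic forms
\begin{align*}
Q_{j,\tau}(V) = \int |V|^2 d\nu^j_{t_j-\tau} \qquad \text{satisfy} \qquad \frac{d}{d\tau} Q_{j,\tau}(V) = 2\int |\nabla V|^2 d\nu^j_{t_j-\tau} \geq 0.
\end{align*}
Using (\ref{Vlower}) at $\tau = 0$ and the Gaussian bound of Theorem \ref{t:bam1}(1) at $\tau = t_j$, we obtain $c\|V\|^2 \leq Q_{j,\tau}(V) \leq C\|V\|^2$.

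By Theorem \ref{t:bam1}(4), there are $\tau_j' \to 0$ with $\NN_{x_j,t_j}(\tau) \leq -\eps_0$ for $\tau \geq \tau_j'$. By the pigeonhole principle there are $\tau_j \to 0$ such that, along a subsequence and for every $\tau > 0$,
\begin{align*}
\NN_{x_j,t_j}(\tau_j\tau) \to W \leq -\eps_0, \qquad Q_{j,\tau_j\tau} \to Q,
\end{align*}
where $Q$ is positive definite. Rescale the flow parabolically by $\tau_j^{-1}$ around $t_j$, and rescale the vector fields so as to preserve their length. By Theorem \ref{t:bam2}(1) the flows subconverge to a shrinking soliton $X \neq \R^4$.

On compact subintervals of $(-\infty,0)$ we have $\iint |\nabla V|^2 d\nu^j_t dt \to 0$, so by the Poincar\'e inequality $|V| - Q(V)^{1/2} \to 0$ in $L^2(d\nu^j_t dt)$. Killing fields which are locally bounded in $L^2$ subconverge smoothly. Hence each $V \in \mathfrak g$ converges to a parallel field of length $Q(V)^{1/2}$ on the regular part of $X$, depending linearly on $V$.

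The local group of an isolated orbifold point fixes no nonzero vector, so $X$ is smooth. A parallel field on a shrinking soliton is a multiple of the gradient of $\IP{V,\nabla f}$. Therefore $X = \Sigma \times \R^k$, where $\Sigma$ is a nonflat shrinking soliton of dimension $4-k \leq 2$. It follows that $k = 2$ and that $\Sigma$ is a round $S^2$ or $\mathbb{RP}^2$. For large $j$ we obtain an embedding of $\Sigma$ in $P$ transverse to the $\GG$-orbits. Then $\Sigma \to B$ is a local diffeomorphism from a closed surface to a contractible surface, which is impossible.
\end{proof}

\subsection{Monotone energy} \label{ss:energy}

In this subsection we fix a collapsing sequence with $k = 1$ on every component of $\TT$. If $V$ is a nowhere vanishing time-independent Killing field of a Ricci flow, then (\ref{bochner}) gives
\begin{align} \label{qdef}
q := -\square \log |V| = |V|^{-2} \left( |\nabla V|^2 - 2 \big|\nabla |V| \big|^2 \right) \geq 0.
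\end{align}
Indeed, $|V|^2q$ is the squared norm of the horizontal part of the skew tensor $\nabla V$. For $\pi = |V|^{-2}V \otimes V$ we have $\divg \pi = -\nabla \log|V|$ and $\IP{\Rc,\pi} = -\partial_t \log |V|$, so
\begin{align} \label{qid}
\IP{\Rc,\pi} - \divg \divg \pi = q.
\end{align}

We first control the fiber length at all times, regular or not. Fix $t_1 < t_2$ in $\TT$, let $z_i$ be the fiber class at time $t_1$, and set $\ell_i(x,t) = d_t(x,z_ix)$ and $\eps_i = \max \ell_i(\cdot,t_1)$.

\begin{lemma} \label{l:fiber}
\begin{enumerate}
\item For each $t \in \TT$ and large $i$, the fiber class at time $t$ is $z_i^{\pm1}$, and $\log(\ell_i(\cdot,t)/\eps_i)$ is bounded independently of $i$.
\item There is $s_0$ such that $\ell_i \geq \eps_i/s_0$ on $M_i \times [t_1,t_2]$ for large $i$.
\item Fix $\rho > 0$. On $\{r \geq \rho\} \cap (M_i \times [t_1,t_2])$ the function $\ell_i$ is smooth for large $i$, and $q_i := -\square \log \ell_i$ satisfies $-o(1) \leq q_i \leq C(\rho)$.
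\end{enumerate}
\end{lemma}

\begin{proof}
Let $t,t' \in \TT \cap [a,a']$ with $|t-t'| < \rho_0^2$, where $\rho_0$ is as in Proposition \ref{p:regtimes}. There is a ball of radius $\rho_0$ on which $g_i(t)$ and $g_i(t')$ are uniformly equivalent. On a smaller ball, the fiber class of either time therefore has displacement tending to zero in both metrics. By Theorem \ref{t:fukaya}(2) each class is a power of the other, so they agree up to inversion. The two fiber lengths are comparable on this ball. They are then comparable everywhere, since $\log \ell_i$ has bounded oscillation at a regular time. As $\TT$ is dense, finitely many such steps prove (1).

At time $t_1$, the group $\GG$ acts properly and the cocompact group $\Gamma_\infty$ preserves $\pm V$. So there is $s_0$ such that $\exp(s_0V)$ moves every point of $P$ by at least $12$. With $n_i = \lfloor s_0/\eps_i \rfloor$ we have $z_i^{n_i} \to \exp(s_0V)$. The displacement function of $z_i^{n_i}$ descends to $M_i$, so at time $t_1$ it is everywhere at least $11$ for large $i$. Now (\ref{displ}) gives $11 \leq n_i \ell_i(x,t) + 10$, which is (2).

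For (3), consider points $(x_i,t_i')$ with $r \geq \rho$ and $t_i' \to t'$, and choose $t'' \in \TT$ with $|t'' - t'| < \rho^2/2$. By (1), after passing to a subsequence there are coordinates around lifts of $x_i$ in which $g_i(t'')$ converges and $z_i = \mathrm{id} + \eps_i(V + o(1))$ smoothly, with $V$ nowhere zero. By Shi's estimates the flows subconverge smoothly in the same coordinates, on a ball of radius $c\rho$ and a time interval containing $t'$ and $t''$ in its interior. The field $V$ is Killing for the limit flow, and $\ell_i/\eps_i \to |V|$ smoothly in space and time. So (3) follows from (\ref{qdef}).
\end{proof}

\begin{defn}
Let $u_i = e^{-f_i}$ be a positive solution of the conjugate heat equation on $M_i$ with unit mass. At regular times, and for large $i$, we set
\begin{align*}
\WW_i(t) &= \int_{M_i} \left[ t \left(R + |\nabla f_i|^2\right) + \log (u_i \ell_i) \right] u_i \, dV + \frac32 \log t,\\
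\DD_i(t) &= \int_{M_i} \left[ 2t \left| \Rc + \nabla^2 f_i + \frac{g_i - \pi_i}{2t} \right|^2 + q_i^+ \right] u_i \, dV.
\end{align*}
\end{defn}

Both $\WW_i$ and $\DD_i\, dt$ are scale invariant. For an exactly invariant metric, $\WW_i$ is Lott's expander entropy \cite{Lott2} up to a constant.

Let $\varphi$ be a smooth positive function on $O_{t_2}$ with $\int \varphi^2 = 1$, and pull it back to $M_i$. Let $u_i$ be the unit mass solution on $(0,t_2]$ for which $u_i(t_2)$ is a constant multiple of $\varphi^2/\ell_i$. The scalar curvature of $P$ is $R_O - q - 2|V|^{-1}\Delta_O |V|$. Using this, (\ref{meas}) and an integration by parts, we find that $\WW_i(t_2)$ converges to
\begin{align} \label{wphi}
w(\varphi) = t_2 \int_{O} \left[ 4|\nabla\varphi|^2 + \left( R_O - q - \big|\nabla \log|V|\big|^2 \right) \varphi^2 \right] + \int_O \varphi^2 \log \varphi^2 + \frac32 \log t_2.
\end{align}
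The next proposition allows singular times between $t_1$ and $t_2$.

\begin{prop} \label{p:monotone}
For these $u_i$, every $t_1 \in \TT \cap (0,t_2)$, and every compact $J \subset \TT \cap [t_1,t_2]$,
\begin{align*}
\limsup_{i \to \infty} \left( \WW_i(t_1) + \int_J \DD_i \, dt \right) \leq w(\varphi).
\end{align*}
\end{prop}

\begin{proof}
We drop the index $i$ from $u_i$ and $f_i$. Constants $C$ are independent of $i$ and of the parameters $A, \rho, J'$ introduced below. Let $\FF = \int (R + |\nabla f|^2)u\,dV$ and
\begin{align*}
\Phi = t \FF + \int u \log u \, dV + \frac32 \log t, \qquad \text{so that} \qquad \WW_i = \Phi + \int u \log \ell_i \, dV.
\end{align*}
Write $S = \Rc + \nabla^2 f$. Perelman's formulas \cite{Per} give $\FF' = 2\int |S|^2u$ and $(\int u\log u)' = \FF = \int (\operatorname{tr} S) u$. Hence at all times
\begin{align} \label{Phi1}
\Phi' = \int \left( 2t|S|^2 + 2 \operatorname{tr} S \right) u\, dV + \frac{3}{2t} \geq -\frac1{2t}.
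\end{align}
Let $J'$ be compact with $J \subset J' \subset \TT \cap [t_1,t_2]$. Integrating by parts and using (\ref{qdef}) and (\ref{qid}), we have uniformly on $J'$
\begin{align*}
\int \IP{S,\pi_i} u\, dV = \int \left( \pi_i(\nabla f,\nabla f) + \IP{\Rc,\pi_i} - \divg\divg \pi_i \right) u \, dV \geq \int q_i^+ u\, dV - o(1).
\end{align*}
Since $|g_i - \pi_i|^2 \to 3$, completing the square in (\ref{Phi1}) yields
\begin{align} \label{Phi2}
\Phi' \geq \DD_i + \int q_i^+ u \, dV - o(1) \qquad \text{on } J'.
\end{align}

It remains to follow $\int u \log \ell_i$ through the singular times. By the maximum principle $u \leq C/\eps_i$ on $[t_1,t_2]$. By the monotonicity of $\FF$ and the lower bound for $R$, also $\int |\nabla u|^2/u \leq C$ there. Each point of $M_i \times [t_1,t_2]$ has a lift in $\Omega(p,t_1,D+5)$. For $0 \leq n \leq 1/\eps_i$ the element $z_i^n$ moves every point by at most $1$ at time $t_1$. So the given point has at least $1/\eps_i$ lifts in $\Omega(p,t_1,D+6)$. Theorem \ref{t:bam1}(5) and the Cauchy--Schwarz inequality now give, for every $\rho>0$,
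\begin{align} \label{small}
\int_{t_1}^{t_2}\!\! \int_{\{r \leq 2\rho\}} u \leq C\rho^{7/2}, \qquad \int_{t_1}^{t_2}\!\! \int_{\{r \leq 2\rho\}} |\nabla u| \leq C \rho^{7/4}.
\end{align}

Let $h = \log(s_0\ell_i/\eps_i)$, which is nonnegative by Lemma \ref{l:fiber}(2). For $A \geq 1$ set $\psi = A(1 - e^{-h/A})$. Then $0 \leq \psi \leq A$, and $|\psi - h| \leq C/A$ at the times $t_1$ and $t_2$. On $\{r \geq \rho\}$,
\begin{align*}
\square \psi = e^{-h/A} \left( -q_i + A^{-1}|\nabla h|^2 \right) \geq -q_i^+ + A^{-1}|\nabla\psi|^2.
\end{align*}
Let $\eta \in [0,1]$ be a function of $r/\rho$ which vanishes for $r \leq \rho$ and equals $1$ for $r \geq 2\rho$, with $|\nabla\eta|^2 + |\partial_t\eta| \leq C\rho^{-2}$. We take $\rho$ so small that $\eta \equiv 1$ at $t_1$ and $t_2$. Then
\begin{align*}
\frac{d}{dt} \int \eta^2 \psi u \, dV &= \int \left[ \left( \eta^2 \square\psi - 2\eta\IP{\nabla\eta,\nabla\psi} + \psi\,\partial_t \eta^2 \right) u + \psi \IP{\nabla \eta^2, \nabla u} \right] dV\\
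&\geq -\int \eta^2 q_i^+ u \, dV - CA \int_{\{r \leq 2\rho\}} \left( \rho^{-2} u + \rho^{-1}|\nabla u| \right) dV.
\end{align*}
We integrate in time, using (\ref{small}), and using Lemma \ref{l:fiber}(3) outside $J'$. Adding (\ref{Phi2}) on $J'$ and (\ref{Phi1}) outside $J'$ gives
\begin{align*}
\WW_i(t_2) - \WW_i(t_1) \geq \int_{J} \DD_i\, dt - C(\rho) \big| [t_1,t_2] \setminus J' \big| - CA\rho^{3/4} - \frac CA - o(1).
\end{align*}
Now let $i \to \infty$, then let $J'$ exhaust the set $\TT \cap [t_1,t_2]$ of full measure, then let $\rho \to 0$, and finally let $A \to \infty$.
\end{proof}

\subsection{Rigidity} \label{ss:rigid}

\begin{lemma} \label{l:rigid}
Consider flows $(M_i,g_i(t))$ on a compact interval $J \subset (0,\infty)$ which satisfy the hypotheses of Theorem \ref{t:fukaya} uniformly in $t$, and converge to a limit with $k=1$. Suppose $\int_J \DD_i\, dt \to 0$ for some positive unit mass conjugate heat solutions $u_i$. Then the limit is $(\mathbb H^3, 4t g_{\mathrm{hyp}}) \times \R$. Moreover, for $t$ in the interior of $J$,
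\begin{align*}
\WW_i(t) \to -\tfrac32 - \log(8v),
\end{align*}
where $v$ is the volume of $O$ in the metric of curvature $-1$.
\end{lemma}

\begin{proof}
Lift $\Vol(g_i)u_i$ to $\tM_i$. Counting fundamental domains shows that its integrals over balls of a large fixed radius are bounded above and below. By interior estimates and the strong maximum principle, constant multiples of $u_i$ subconverge smoothly, in the interior of $J$, to a positive $\Gamma_\infty$-invariant function $e^{-f}$. In the limit $q = 0$ and
\begin{align*}
\Rc + \nabla^2 f + \frac{g - \pi}{2t} = 0.
\end{align*}
Pairing with $\pi$ gives $\Delta \log|V| = \IP{\nabla f, \nabla \log|V|}$. As $|V|$ is invariant under a cocompact group, it is constant by the maximum principle. Since $q = 0$, the field $V$ is parallel and $P = B \times \R$. Thus $O$ is a compact expanding gradient soliton. The maximum principle gives $R \geq -\frac3{2t}$ on such a soliton, so $\Delta f \leq 0$ and $f$ is constant. Hence $B$ has constant curvature $-\frac1{4t}$. Finally, $tR \to -\frac32$, and $u_i\ell_i \to 1/((4t)^{3/2}v)$ by (\ref{meas}). This gives the limit of $\WW_i$.
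\end{proof}

\begin{prop} \label{p:k1}
If a collapsing sequence has $k = 1$ on every component of $\TT$, then at every $t \in \TT$ the limit is $(\mathbb H^3, 4tg_{\mathrm{hyp}}) \times \R$.
\end{prop}

\begin{proof}
By Lemma \ref{l:fiber}(1), the group $\Pi = \pi_1^{\mathrm{orb}}(O_t) \cong \Gamma_i/\IP{z_i}$ does not depend on $t \in \TT$. Fix $t_2 \in \TT$ and any $\varphi$ as in \S\ref{ss:energy}. We first identify the limit of the energy as $t \to 0$.

Consider those intervals $J_j$ of (\ref{Jj}) which lie in $(0,t_2)$. For $t \in J_j$, the orbifold $O_t$ has diameter at most $Dt^{1/2}$, and curvature at least $-C(D)/t$ by O'Neill's formula. So $R \geq -2/t$, Jensen's inequality, (\ref{meas}) and volume comparison give
\begin{align*}
\liminf_{i \to \infty} \WW_i(t) \geq -2 - \log \left( t^{-3/2} \Vol(O_t) \right) \geq -C(D).
\end{align*}
Pass to a subsequence so that $d_j = \lim_i \int_{J_j}\DD_i\,dt$ and $w_j = \lim_i \WW_i(t_j')$ exist for all $j$, where $t_j'$ is the midpoint of $J_j$. Proposition \ref{p:monotone} and the last inequality imply that $\sum d_j < \infty$, and that $s_j^{-3/2}\Vol(O_{s_j})$ is bounded away from zero.

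Choose $i(j)$ increasing sufficiently quickly, and consider the flows $s_j^{-1}g_{i(j)}(s_jt)$ on $[1,1+c]$. They satisfy the hypotheses of Theorem \ref{t:fukaya}. At $t=1$ they have the same Gromov--Hausdorff limits as the rescaled orbifolds $O_{s_j}$, and these limits are three-dimensional by the lower volume bound. So again $k=1$.

The fiber subgroup of this new sequence contains $z_{i(j)}$, and its quotient by $\IP{z_{i(j)}}$ is a finite cyclic normal subgroup of $\Pi$. By Smith theory, a group acting effectively, properly and cocompactly on a contractible manifold has no nontrivial subgroup of this kind. So the fiber class is $z_{i(j)}^{\pm1}$, and since $d_j \to 0$, Lemma \ref{l:rigid} applies. We conclude that $\Pi$ is isomorphic to a cocompact lattice in $\mathrm{Isom}(\mathbb H^3)$, whose covolume $v$ is determined by Mostow rigidity, and that along a subsequence
\begin{align} \label{wlimit}
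w_j \to -\tfrac32 - \log(8v).
\end{align}

We now choose $\varphi$. A finite regular cover of $O_{t_2}$ is a closed orientable aspherical three-manifold whose fundamental group is a hyperbolic lattice. By Perelman's work it is diffeomorphic to a hyperbolic manifold, and its Yamabe invariant is $-6\Vol_{\mathrm{hyp}}^{2/3}$ (\cite{And}, \cite{KL} \S 93, \cite{AIL}). The Yamabe minimizer in a negative conformal class is unique up to scale, so it descends to $O_{t_2}$. This gives $\varphi > 0$ with $\int\varphi^2 = 1$ and
\begin{align*}
\int_O \left( 8|\nabla\varphi|^2 + R_O\varphi^2 \right) \leq -6v^{2/3} \|\varphi\|_{L^6}^2.
\end{align*}
By Jensen's inequality $\int \varphi^2\log\varphi^2 \leq \frac32 \log \|\varphi\|^2_{L^6}$. With $y = t_2\|\varphi\|_{L^6}^2$, formula (\ref{wphi}) gives
\begin{align*}
w(\varphi) \leq -6v^{2/3}y + \tfrac32\log y \leq -\tfrac32 - \log(8v),
\end{align*}
where the maximum over $y$ is attained at $y = \frac14v^{-2/3}$.

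The limit (\ref{wlimit}) holds for this $\varphi$ as well. Applying Proposition \ref{p:monotone} with $t_1 = t_j'$ and letting $j \to \infty$, we find that $\int_J\DD_i\,dt \to 0$ for every compact interval $J \subset \TT\cap(0,t_2)$. Since $t_2 \in \TT$ was arbitrary, Lemma \ref{l:rigid} finishes the proof.
\end{proof}

\begin{thm} \label{t:coll}
Every collapsing sequence has a subsequence whose flows extend to $[0,2]$, with uniformly bounded curvature on $[1,2]$.
\end{thm}

\begin{proof}
If $k \geq 2$ on some component of $\TT$ we apply Proposition \ref{p:codim2}, and otherwise we apply Proposition \ref{p:k1}. In both cases there is $t_0 \in \TT$ such that the flow starting from $(P,g(t_0))$ is immortal. The result follows from Lemma \ref{l:persist}.
\end{proof}

\section{The noncollapsed case} \label{s:noncoll}

In this section $\Theta \subset O(4)$ is a nontrivial finite group acting freely on $S^3$, and $A(a,a') \subset \R^4/\Theta$ is the annulus $a < |x| < a'$. Constants may depend on $\Theta$.

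\subsection{A topological obstruction}

The following is a version of \cite{Zhang} Theorem 6.1 and of the obstruction in \cite{CFSZ}. We recall the proof because our ambient manifold is open.

\begin{lemma} \label{l:ALE}
Let $X$ be a smooth Ricci-flat ALE four-manifold asymptotic to $\R^4/\Theta$, and let $W \subset X$ be the compact domain bounded by a large coordinate sphere. Then $W$ does not embed in a closed aspherical four-manifold $M$.
\end{lemma}

\begin{proof}
By volume comparison $\pi_1(W) = \pi_1(X)$ is finite. Since $\pi_1(M)$ is torsion-free, an embedding would lift to the contractible manifold $\tM$. Let $W'$ be the closure of $\tM \setminus W$. The Mayer--Vietoris sequence gives $H_2(W) = 0$ and $H_1(S^3/\Theta) \cong H_1(W) \oplus H_1(W')$. Thus $W$ is a rational homology ball, with $\chi = 1$ and signature $\sigma = 0$. Moreover
\begin{align*}
H_1(W') \cong H_2(W,\partial W) \cong H^2(W) \cong H_1(W),
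\end{align*}
so the abelianization of $\Theta$ is a direct sum of two isomorphic groups. By the classification of spherical space forms, $\Theta$ is conjugate in $O(4)$ to a binary dihedral or binary icosahedral subgroup of $SU(2)$. Its Dynkin diagram has rank $n \geq 4$.

Every Ricci-flat ALE space satisfies $2(\chi - |\Theta|^{-1}) \geq 3|\sigma - \eta|$, where $\eta$ is the eta invariant of $S^3/\Theta$ \cite{Nak}. Kronheimer's spaces \cite{Kr} have $\chi = n+1$ and $|\sigma| = n$, which gives $3|\eta| \geq n - 2 + 2|\Theta|^{-1} > 2$. The inequality for $X$ gives $3|\eta| < 2$, a contradiction.
\end{proof}

\subsection{Curvature decay on conical necks}

\begin{defn}
A hypersurface $\Sigma \subset (M,g)$ is an \emph{$\eps$-link of radius $\rho$} if it has constant mean curvature $3/\rho$, and is the image of $\{|x| = 1\}$ under an embedding of $A(\eps,\eps^{-1})$ for which the pullback of $\rho^{-2}g$ is $\eps$-close to the flat metric in $C^{\lfloor 1/\eps \rfloor}$. An \emph{$\eps$-neck of size $L$} in a Ricci flow is a smooth family $\Sigma(\rho,t)$, $1 \leq \rho \leq L$, $|t| \leq L^2$, in which $\Sigma(\rho,t)$ is an $\eps$-link of radius $\rho$ for $g(t)$.
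\end{defn}

We record some elementary properties, valid for small $\eps$. No nonzero linear function is $\Theta$-invariant, so the Jacobi operator $\Delta + 3$ of $S^3/\Theta$ is invertible. By the implicit function theorem, an $\eps$-link lies in a unique local foliation by constant mean curvature hypersurfaces, which depends smoothly on the metric. An $\eps$-link cannot lie in an almost Euclidean ball, since it is strictly convex and is not a sphere.

It follows that distinct leaves of a neck at a given time are disjoint. Indeed, leaves of comparable radii belong to one local foliation, and a leaf meeting a much larger leaf would lie in an almost Euclidean ball. The radius therefore defines a smooth function $b$ on the neck, and we set $Z = b\nabla b$. By smooth dependence on the metric,
\begin{align} \label{rough}
b^2|\Rm| + \big| |\nabla b| - 1 \big| + |\nabla Z - g| + b\,|\partial_t b| + b^2|\nabla \partial_t b| \leq C\eps.
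\end{align}

We also need a linear estimate:
\begin{align} \label{linear}
\begin{gathered}
\text{if } |\Rm| \leq \kappa\rho^{-2} \text{ on } \{\rho/4 \leq b \leq 4\rho\} \text{ during } [t-\rho^2,t], \text{ then}\\
\rho^4|\nabla^2\Rm| + |\nabla Z - g| \leq C\kappa \text{ on } \Sigma(\rho,t).
\end{gathered}
\end{align}
To see this, scale so that $\rho = 1$. Interior estimates for $\square\Rm = \Rm*\Rm$ bound the derivatives of curvature by $C\kappa$. On the simply connected cover of a smaller annulus there is then a coframe which is parallel up to $O(\kappa)$. It integrates to a map to $\R^4$ which is isometric up to $O(\kappa)$, and averaging over $\Theta$ makes this map equivariant (cf. \cite{BKN}). In the resulting coordinates the metric is $O(\kappa)$-close to the flat cone, so $b$ is $O(\kappa)$-close to $|x|$ in $C^2$.

\begin{lemma} \label{l:liouville}
Let $K$ be a solution of the heat equation on $(\R^4\setminus\{0\}) \times \R$, with values in algebraic curvature tensors, which satisfies the second Bianchi identity. If $|K| \leq \max(|x|^{-7/2},|x|^{-3/2})$, then $K = 0$.
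\end{lemma}

\begin{proof}
Regard $K$ as a locally integrable $\Lambda^2$-valued two-form on $\R^4$, depending on time. The distributions $\square K$ and $dK$ are supported on $\{x = 0\}$. Let $\phi$ be a test function which is $O(|x|^n)$. Cutting $\phi$ off at radius $s$ shows that $\IP{\square K,\phi} = O(s^{n-3/2})$ and $\IP{dK,\phi} = O(s^{n-1/2})$ as $s \to 0$. Therefore
\begin{align*}
\square K = (\alpha_0 + \alpha_1(\partial_x))\delta, \qquad dK = \omega\,\delta,
\end{align*}
where $\delta$ is the Dirac mass in $x$, $\alpha_1(\xi)$ is linear in $\xi$, and all coefficients are distributions in $t$. The identity $d\square K = \square dK$ reads
\begin{align*}
\xi \wedge (\alpha_0 + \alpha_1(\xi)) = \partial_t\omega - |\xi|^2\omega.
\end{align*}
Wedging the quadratic part with $\xi$ gives $\xi\wedge\omega = 0$ for all $\xi$, so the three-form $\omega$ vanishes. Then $\xi \wedge \alpha_0 = 0$ for all $\xi$, so $\alpha_0 = 0$. Also $\xi\wedge\alpha_1(\xi) = 0$, so by exactness of the Koszul complex $\alpha_1(\xi) = \xi\wedge\theta$ for a $\Lambda^2$-valued one-form $\theta$ independent of $\xi$.

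If $e,e' \perp \xi$, the symmetry of curvature tensors gives $\alpha_1(\xi)(\cdot,\cdot,e,e') = \alpha_1(\xi)(e,e',\cdot,\cdot) = 0$. Thus the one-form $\theta(\cdot)(e,e')$ is proportional to every nonzero $\xi$ in a two-dimensional space, and so $\theta = 0$. Hence $K$ solves the heat equation on all of $\R^4\times\R$. The averages of $|K|$ over large parabolic cylinders tend to zero, so $K = 0$ by the mean value inequality.
\end{proof}

\begin{prop} \label{p:decay}
If $\eps$ is sufficiently small, then on every $\eps$-neck of size $L$,
\begin{align*}
|\Rm| \leq b^{-7/2} + d^{-1/2}b^{-3/2}, \qquad \text{where } d = (L^2 - |t|)^{1/2}.
\end{align*}
\end{prop}

\begin{proof}
Suppose this fails for a sequence of necks with $\eps_j \to 0$. On each neck choose a point where the ratio of $|\Rm|$ to the right hand side is maximal, hence greater than $1$. Let $b_j,d_j$ be the values of $b,d$ there. By (\ref{rough}),
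\begin{align*}
b_j^{-3/2} + (b_j/d_j)^{1/2} \leq C\eps_j,
\end{align*}
so $b_j \to \infty$ and $L_j/b_j \geq d_j/b_j \to \infty$. After a time shift and parabolic rescaling by $b_j^{-2}$, the necks converge smoothly to the static flow on $(\R^4\setminus\{0\})/\Theta$, defined for all time, and $d/d_j \to 1$ on compact sets.

Divide $\Rm$ by its norm at the chosen point. By maximality and interior estimates, these tensors subconverge smoothly to a nonzero tensor whose lift satisfies the hypotheses of Lemma \ref{l:liouville}. This is a contradiction.
\end{proof}

\subsection{A Riccati inequality for the mass}

From now on $\eps$ is fixed and small.

\begin{prop} \label{p:ricciflat}
Consider $\eps$-necks of size $L_i \to \infty$ on which $R \geq -o(1)$. There is $b_0$ such that $\Rc \to 0$ uniformly on $\{2b_0 \leq b \leq T, \ |t| \leq T\}$, for every $T$.
\end{prop}

\begin{proof}
Fix a large $\rho$. The constants below are independent of $\rho$, and $i$ is large depending on $\rho$. By Proposition \ref{p:decay} and (\ref{linear}), for $4 \leq b \leq 2\rho$ and $|t| \leq L_i^2/2$,
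\begin{align} \label{decay}
b^2|\Rm| + b^4|\partial_t\Rm| + |\nabla Z - g| \leq Cb^{-3/2}.
\end{align}
Let $\zeta = (1 - (b_0/b)^{3/2})_+$, with $b_0 \geq 4$. On $\R^4$ we have $\Delta|x|^{-3/2} = -\frac34|x|^{-7/2}$, so (\ref{rough}) gives $(\partial_t + \Delta)\zeta \geq \frac12b_0^{3/2}b^{-7/2}$ for $b > b_0$. By (\ref{decay}) we can fix $b_0$, independently of $\rho$, so that
\begin{align} \label{subsol}
(\partial_t + \Delta - R)\,\zeta^2 \geq 0 \qquad \text{for } b \leq 2\rho.
\end{align}
Let $\eta \in [0,1]$ be a fixed smooth function of $b/\rho$, equal to $1$ for $b \leq \rho$ and to $0$ for $b \geq 2\rho$. With $G = \Rc - \frac12Rg$, define
\begin{align*}
E(t) = \int \zeta^2 \left( R\,\eta - G(Z,\nabla\eta) \right) dV, \qquad F(t) = \int \zeta^2\eta\,|\Rc|^2 dV.
\end{align*}
The term in $E$ involving $G$ plays the role of the mass at radius $\rho$.

Since $\divg G = 0$ and $\operatorname{tr}G = -R$, integrating the divergence of $\zeta^2\eta\,G(Z,\cdot)$ gives
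\begin{align*}
E = \int \eta \left( G(Z,\nabla\zeta^2) + \zeta^2\IP{G,\nabla Z - g} \right) dV.
\end{align*}
By (\ref{decay}) the integrand is bounded by $C\eta\zeta b^{-3/2}|\Rc|$. As $\int\eta\, b^{-3}dV \leq C\rho$, we obtain
\begin{align} \label{EF}
E^2 \leq C\rho F.
\end{align}

Next, $\square R = 2|\Rc|^2$ gives
\begin{align*}
\frac d{dt}\int R\zeta^2\eta\,dV = 2F + \int R\,(\partial_t + \Delta - R)(\zeta^2\eta)\,dV.
\end{align*}
In the last integral, the term in which $\eta$ is not differentiated is at least $-o(1)$, by (\ref{subsol}) and the lower bound for $R$. The other terms are supported in $\{\rho \leq b \leq 2\rho\}$, where they are pointwise $O(\rho^{-11/2})$ by (\ref{rough}) and (\ref{decay}). The same bound holds for the time derivative of $\zeta^2G(Z,\nabla\eta)\,dV$. Using (\ref{EF}), we conclude that
\begin{align} \label{riccati}
E' \geq 2F - C\rho^{-3/2} \geq c\rho^{-1}E^2 - C\rho^{-3/2} \qquad \text{for } |t| \leq L_i^2/2.
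\end{align}

Suppose $c\rho^{-1}E^2 > 2C\rho^{-3/2}$ at some time in $[-T,T]$. Then (\ref{riccati}) forces $E$ to blow up, forward in time if $E > 0$ and backward if $E<0$, within a time depending only on $\rho$. This is impossible for large $i$. So $|E| \leq C\rho^{-1/4}$ on $[-T,T]$, and integrating (\ref{riccati}) gives
\begin{align*}
\limsup_{i\to\infty}\int_{-T}^T F\,dt \leq C\rho^{-1/4} + CT\rho^{-3/2}.
\end{align*}
Since $\rho$ is arbitrary, $\Rc \to 0$ in $L^2$ on compact subsets of $\{b > b_0\}$. The derivative bounds give uniform convergence.
\end{proof}

\subsection{Exclusion of orbifold points}

We say that $\Theta$ \emph{occurs} if there are Ricci flows $g_i(t)$, $t \in [-T_i,0]$, $T_i \to \infty$, on closed aspherical four-manifolds $M_i$ with the following two properties. First, $\NN_{x,t}(1) \geq -Y$ for all $x \in M_i$ and $t \in [-2,0]$, with $Y$ independent of $i$. Second, there are embeddings $A(i^{-1},i) \to M_i$ under which $g_i(t)$, $t \in [-2,-1]$, converges locally smoothly to the flat metric.

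\begin{prop} \label{p:nocone}
No nontrivial group $\Theta$ occurs.
\end{prop}

\begin{proof}
Suppose $\Theta$ occurs and has least order among the nontrivial groups which do. For $t \in [-2,-1]$, start from the leaf of mean curvature $3$ near $\{|x| = 1\}$, and continue the constant mean curvature foliation inward for as long as its leaves are $\eps$-links. Let $\beta_i(t)$ be the infimum of the radii reached. Then $\sup_t\beta_i(t) \to 0$ by the convergence to the cone. Also $\beta_i(t) > 0$, since small balls in $(M_i,g_i(t))$ are almost Euclidean.

Choose $L_i \to \infty$ with $L_i\sup\beta_i \to 0$. There are times $t_i \to -\frac32$ such that
\begin{align*}
\beta_i(t) \leq 2\beta_i(t_i) \qquad \text{whenever } |t - t_i| \leq (3L_i\beta_i(t_i))^2.
\end{align*}
To find them, start at $-\frac32$ and move to a time violating this condition as long as there is one. The value of $\beta_i$ at least doubles at each step. So the process stops, and the total displacement is at most $2(3L_i\sup\beta_i)^2$.

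Shift $t_i$ to $0$ and rescale parabolically so that $\beta_i(0) = \frac13$. By local uniqueness the leaves depend smoothly on radius and time, so they form $\eps$-necks of size $L_i$. Since $T_i \to \infty$ we have $R \geq -o(1)$. By Proposition \ref{p:ricciflat}, points $y_i \in \Sigma(2b_0,1)$ satisfy $R(y_i,1) \to 0$. By Theorem \ref{t:bam2}(2), the flows based at $(y_i,1)$ subconverge to a static Ricci-flat orbifold $X$.

Comparison with Dirichlet heat kernels of the necks bounds the density of $\nu_{y_i,1;0}$ from below on each set $\{1 \leq b \leq T\}$. So the necks at time $0$ converge to an end of $X$, diffeomorphic to $S^3/\Theta\times[1,\infty)$, on which $|\Rm| \leq b^{-7/2}$. This end is ALE with group $\Theta$ \cite{BKN}, and it is the only end by the splitting theorem. By the Bishop--Gromov inequality every local group of $X$ has order at most $|\Theta|$, and equality forces $X = \R^4/\Theta$. There are now three cases.

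If $X = \R^4/\Theta$, then the limit of $\Sigma(1,0)$ lifts to a convex hypersurface of constant mean curvature in $\R^4$, that is, to a unit sphere. It is centered at the origin by $\Theta$-invariance. The convergence is smooth away from the vertex, so for large $i$ all leaves of radius in $[\frac14,1]$ at time $0$ are $\eps$-links. This contradicts $\beta_i(0) = \frac13$.

If $X$ has a nontrivial local group of order less than $|\Theta|$, then rescaling slowly around that point shows that this group occurs. This contradicts the choice of $\Theta$.

Otherwise $X$ is smooth. Its compact subsets embed in $M_i$ for large $i$, which contradicts Lemma \ref{l:ALE}.
\end{proof}

\begin{thm} \label{t:noncoll}
Let $g_i(t)$, $t \in [0,2]$, be Ricci flows on closed aspherical four-manifolds $M_i$. Suppose that $\diam(g_i(t)) \leq Dt^{1/2}$ and $t^{-2}\Vol(g_i(t)) \to v_0 > 0$ for all $t \in [\frac14,2]$, with $v_0$ independent of $t$. Then the curvature is uniformly bounded on $[1,2]$, and a subsequence of $(M_i,g_i(1))$ converges smoothly to a closed Einstein manifold with $\Rc = -\frac12g$. In particular $\chi(M_i) > 0$ for large $i$.
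\end{thm}

\begin{proof}
The volume bound of Theorem \ref{t:bam1}(2), applied on $M_i$ itself, gives $\NN_{x,t}(t/2) \geq -Y$ for $t \in [\frac14,2]$. By (\ref{volmon}),
\begin{align*}
e_i := \int_{1/4}^2\int_{M_i}\left|R + \frac2t\right| dVdt \to 0.
\end{align*}
Suppose $|\Rm|(x_i,t_i) \to \infty$ along a subsequence, with $t_i \in [\frac12,2]$. By Theorem \ref{t:bam1}(4) and the pigeonhole principle there are $\tau_i \to 0$, with $e_i/\tau_i^2 \to 0$, such that $\NN_{x_i,t_i}(\tau_i\tau) \to W \leq -\eps_0$ for all $\tau > 0$.

By Theorem \ref{t:bam2}(1), the flows rescaled by $\tau_i^{-1}$ subconverge to an orbifold shrinking soliton other than $\R^4$. It is scalar-flat because $e_i/\tau_i^2 \to 0$. It is therefore Ricci-flat, and the Hessian of its potential is a positive multiple of the metric. So it is a flat cone $\R^4/\Theta$ with $\Theta$ nontrivial. This contradicts Proposition \ref{p:nocone}.

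Thus the curvature is uniformly bounded on $[\frac12,2]$. With the bounds on volume and diameter, Hamilton's compactness theorem gives a smooth closed limit flow on $(\frac12,2]$. It has $R = -2/t$, so $\Rc = -\frac1{2t}g$ by the evolution equation for $R$. The last claim follows from the Chern--Gauss--Bonnet formula.
\end{proof}

\section{Type III decay and convergence} \label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Suppose the theorem fails for some $D$. Taking counterexamples with $\Lambda = C = i$ and rescaling to $T = 1$, we obtain flows $(M_i,g_i(t))$ with $\chi(M_i) = 0$ and $\diam(g_i(t)) \leq Dt^{1/2}$ on $[i^{-1},1]$. No subsequence of these extends to $[0,2]$ with uniformly bounded curvature on $[1,2]$.

The functions $v_i(t) = t^{-2}\Vol(g_i(t))$ are nonincreasing, and they are bounded by $C(D)$ on $[i^{-1},1]$ by Theorem \ref{t:bam1}(2). So a subsequence converges pointwise on $(0,1]$ to a bounded nonincreasing function. Let $v_0$ be its limit as $t \to 0$.

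If $v_0 > 0$, then for $s_i \to 0$ sufficiently slowly the flows $s_i^{-1}g_i(s_it)$ satisfy the hypotheses of Theorem \ref{t:noncoll}. This gives $\chi(M_i) > 0$, a contradiction. So $v_0 = 0$ and the $g_i$ form a collapsing sequence, which contradicts Theorem \ref{t:coll}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main1}]
By (\ref{volmon}) the limit $v_0 = \lim_{t\to\infty}t^{-2}\Vol(g(t))$ exists. Let $s_i \to \infty$ and set $g_i(t) = s_i^{-1}g(s_it)$. If $v_0 > 0$ then Theorem \ref{t:noncoll} applies to $g_i$, and if $v_0 = 0$ then Theorem \ref{t:coll} applies. In both cases $s_i\max|\Rm|(\cdot,s_i)$ is bounded along a subsequence. Since the sequence $s_i$ was arbitrary, the flow is type III.

If $v_0 > 0$, Theorem \ref{t:noncoll} also gives $\chi(M) > 0$ and conclusion (1). If $v_0 = 0$, then $\int_M|\Rm|^2dV \leq Ct^{-2}\Vol(g(t)) \to 0$, so $\chi(M) = 0$. In this case the type III bound and Proposition \ref{p:entropy} give smooth subconvergence of the lifted flows on $(0,\infty)$, and Theorem \ref{t:fukaya} provides the group action. Every time in $(0,1)$ is regular. If $k = 1$, Proposition \ref{p:k1} identifies the limit with the soliton $\mathbb H^3\times\R$ for $t < 1$, and hence for all $t$ by uniqueness.
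\end{proof}

\end{document}
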